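\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}

\title[Minimal hypersurfaces of bounded area]{Existence of infinitely many minimal hypersurfaces of bounded area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed simply connected manifold of dimension $4$, $5$, $6$ or $7$, with an arbitrary Riemannian metric, contains infinitely many closed embedded minimal hypersurfaces of uniformly bounded area. For these manifolds this strengthens Song's solution of Yau's conjecture. The conclusion holds for any topology, unless some one-sided minimal hypersurface has a degenerate stable double cover. The proof combines the Morse theory of Marques--Montezuma--Neves with a doubling construction that allows Jacobi fields.
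\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from Yau's conjecture}
By the min-max theory of Almgren, Pitts \cite{Pi} and Schoen--Simon \cite{SS}, a closed Riemannian manifold $(M^{n+1},g)$ with $3\le n+1\le7$ contains a closed embedded minimal hypersurface. Yau \cite{Yau} conjectured that a closed three-manifold contains infinitely many minimal surfaces. In all the above dimensions, the existence of infinitely many was proved by Marques--Neves \cite{MN17} for positive Ricci curvature, by Irie--Marques--Neves \cite{IMN} for generic metrics, and by Song \cite{Song} for all metrics. Z. Wang \cite{Wang} extended Song's method to free boundary minimal hypersurfaces. These proofs extract the hypersurfaces from the widths $\omega_p$, which tend to infinity. They give no bound on the areas.

\subsection{Questions and main results}
\begin{question}\label{q}
Does a closed Riemannian manifold contain infinitely many closed embedded minimal hypersurfaces of uniformly bounded area?
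\end{question}

For generic metrics, Kapouleas \cite{Kap} proposed to obtain such a family by \emph{doubling}, which joins two nearby copies of an unstable minimal surface by many catenoidal necks. Building on Kapouleas--McGrath \cite{KM}, Chu--Stern \cite{CS} carried this out in dimension three for generic metrics. We treat the higher dimensions, and we do not perturb the metric.

\begin{theorem}\label{main}
Let $(M^{n+1},g)$ be a closed Riemannian manifold with $4\le n+1\le7$. Suppose that no one-sided closed embedded minimal hypersurface has a degenerate stable two-sided cover. Then $M$ contains infinitely many connected closed embedded minimal hypersurfaces of uniformly bounded area.

In particular, this holds for every metric if $H^1(M;\mb Z_2)=0$, for instance if $M$ is simply connected.
\end{theorem}

Our proof does not cover dimension three or manifolds with boundary, and we do not know how to remove the hypothesis on one-sided hypersurfaces.

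Theorem \ref{main} follows from two results. We call an isolated two-sided minimal hypersurface \emph{essential} if its local homology as a critical point is non-zero (Definition \ref{def:ess}). Non-degenerate hypersurfaces are essential.

\begin{theorem}\label{thm:ess}
Let $M$ be as in Theorem \ref{main}, and suppose that
\begin{equation}\tag{F}
\text{for each $A$, only finitely many minimal hypersurfaces have area at most $A$.}
\end{equation}
Then $M$ contains an essential unstable minimal hypersurface.
\end{theorem}

\begin{theorem}\label{thm:double}
Let $\Sigma^n$, $n\ge3$, be an essential unstable minimal hypersurface in a Riemannian manifold. For every large $N$ there is an embedded minimal hypersurface $S_N$ made of two copies of $\Sigma$ joined by $N$ necks, and $S_N\to2\Sigma$ as varifolds.
\end{theorem}

\subsection{Difficulties}
For an arbitrary metric, min-max may produce multiples of degenerate stable hypersurfaces \cite{WZ}. Suppose that two sheets near such a hypersurface gain area $d^q$ by moving a distance $d$ apart. A neck between them costs area $d^n$. If $q\le n$, necks are cheap, and the degree of the homology carried by a multiple is not controlled by the multiplicity alone. We therefore examine only homology of degrees one and two. The key point is that, in a suitably enlarged metric, a connected hypersurface with several sheets has index at least two (Lemma \ref{lem:wall}).

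The second difficulty is that $\Sigma$ may have Jacobi fields. The necks must then be balanced together with a finite-dimensional variable of saddle type, so their positions cannot be found by minimizing an interaction energy. General critical points of that energy may have necks too close together to be glued. We show that critical points of bounded index do not (Proposition \ref{prop:sep}). The reason is Earnshaw's classical observation that Coulomb interactions have traceless Hessians.

\subsection{Outline of the proof}
As in \cite{Song,Wang}, we cut $M$ down to a core with the Frankel property and attach cylindrical ends. If no unstable hypersurface is essential, the unstable ones can be deleted from the Morse complex. The first homology of the sublevel sets then shows that the core contains at most one two-sided stable hypersurface. All widths are multiples of its area, which contradicts their growth.

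For Theorem \ref{thm:double}, gluing reduces the area to a function of finitely many variables, defined when the necks are well separated. As in \cite{CS}, its main term is a Coulomb energy. We extend the error term to all configurations with a small upper bound on its Hessian. Morse theory gives a critical point of bounded index, and this point lies where the gluing is valid.

Section \ref{sec:pre} contains preliminaries. Theorems \ref{thm:ess}, \ref{thm:double} and \ref{main} are proved in Sections \ref{sec:ess}, \ref{sec:double} and \ref{sec:main}. The gluing estimates are in Appendix \ref{app}.

\section{Preliminaries for minimal hypersurfaces}\label{sec:pre}
Minimal hypersurfaces are smooth, closed, embedded and connected, and $M$ is connected. We write $|S|$ for area. Homology has $\mb Z_2$ coefficients.

\subsection{Essential hypersurfaces}\label{sub:ess}
Let $\Sigma$ be two-sided and minimal, with Jacobi operator $L=\Delta+V$. Let $E_0$ be the sum of the non-positive eigenspaces of $-L$. By the implicit function theorem, for small $k\in E_0$ there is a unique small normal graph $\Sigma_k$ which is critical for area among graphs with $E_0$-component $k$. Put $f(k)=|\Sigma_k|$. The critical points of $f$ are exactly the minimal graphs near $\Sigma$, with the same index. The same construction applies to nearby metrics.

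If $0$ is an isolated critical point, it has arbitrarily small \emph{Gromoll--Meyer neighborhoods} $W$ \cite{GM}. Such a $W$ is a compact manifold with corners containing no other critical point. Its boundary consists of faces $W^\pm\subset\{f=f(0)\pm\gamma\}$, $\gamma>0$, and of gradient lines joining them. The group $H_*(W,W^-)$ does not depend on $W$.

\begin{definition}\label{def:ess}
$\Sigma$ is \emph{essential} if $0$ is an isolated critical point of $f$ and $H_*(W,W^-)\ne0$. By Lefschetz duality, the last condition is equivalent to $H_*(W,W^+)\ne0$.
\end{definition}

\subsection{Construction of the core}
A side of a two-sided minimal hypersurface $\Gamma$ is \emph{contracting} (resp.\ \emph{expanding}) if near $\Gamma$ it is foliated by hypersurfaces whose mean curvature vectors are non-zero and point towards (resp.\ away from) $\Gamma$. For one-sided $\Gamma$ we use the double cover. An unstable $\Gamma$ has two expanding sides. A stable $\Gamma$ is a leaf of a local foliation by constant mean curvature hypersurfaces \cite{BBN}. So under (F) each of its sides is contracting or expanding. A \emph{stable saddle} is a two-sided stable $\Gamma$ with two expanding sides. It is necessarily degenerate.

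The next lemma is Song's construction. We add a finiteness argument of Kneser--Haken type, since (F) allows infinitely many stable hypersurfaces. It uses the stable Bernstein theorem: a complete two-sided stable minimal hypersurface in $\mb R^{n+1}$, $3\le n\le6$, is flat \cite{CL,CLMS,Maz,HLW}. The case $n=6$ is the recent preprint \cite{HLW}.

\begin{lemma}\label{lem:core}
Under the hypotheses of Theorem \ref{thm:ess}, cutting $M$ along minimal hypersurfaces yields a compact connected manifold $U$ with the following properties.
\begin{enumerate}
\item $\partial U$ is minimal and contracting in $U$, or empty.
\item One-sided minimal hypersurfaces in $\Int U$ have unstable double covers.
\item Two-sided minimal hypersurfaces in $\Int U$ separate $U$ and have two expanding sides. Any two of them intersect, and each has larger area than every component of $\partial U$.
\end{enumerate}
\end{lemma}
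\begin{proof}
As long as possible, cut along an interior minimal hypersurface all of whose sides are contracting and keep one component, or cut along a separating one with a contracting side and keep that side.

Suppose that this does not stop. Disjoint one-sided hypersurfaces are independent in $H_n(M)$, so by (F) we get disjoint two-sided stable $T_1,T_2,\dots$ with $|T_{i+1}|>2|T_i|$. Their curvatures are uniformly bounded, by the stable Bernstein theorem and a blow-up argument. Hence there is $v>0$ such that any component of $M\setminus(T_1\cup\dots\cup T_m)$ of volume less than $v$ is a thin interval bundle. Two different $T_i$ cannot bound such a bundle, because their areas are not close. So for $m\ge2$ it is a twisted bundle over a one-sided hypersurface. The number of components is therefore bounded independently of $m$. But it is at least $m+1-\dim H_n(M)$, a contradiction.

Thus we reach $U$ satisfying (1) and (2), and $\Int U$ contains no two-sided local minimizer. Let $\Gamma\subset\Int U$ be two-sided. If it does not separate, it has an expanding side. Cut along $\Gamma$ and minimize area among hypersurfaces separating its two copies. The minimizer has area less than $|\Gamma|$, so it has an interior component, which is impossible. Hence $\Gamma$ separates, and both its sides are expanding. Two disjoint such hypersurfaces would likewise be separated by a minimizer with an interior component. Finally, minimize area in the homology class of $\Gamma$ on one side of $\Gamma$. The minimizer must be the part of $\partial U$ on that side, and its area is less than $|\Gamma|$.
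\end{proof}

\subsection{Morse theory for generic metrics}
On a closed manifold of dimension $3$ to $7$, let $\mc Z$ be the space of mod $2$ boundaries with the $\mathbf F$-metric. Let $\mc Z^c$ be the subset of mass less than $c$. A \emph{cell of index $j$} is an element of $\mc Z$ which is a disjoint union, possibly empty, of minimal hypersurfaces of total index $j$.

\begin{theorem}[{\cite[Section 3]{MMN}}]\label{thm:MMN}
For a generic metric, cells have distinct areas, and finitely many of them satisfy given bounds on index and area. Moreover:
\begin{enumerate}
\item $H_j(\mc Z^{c'},\mc Z^c)=0$ if no cell of index $j$ has area in $[c,c')$;
\item if $S$ is a cell of index $j$ and $c<|S|<c'$ are close to $|S|$, then $H_j(\mc Z^{c'},\mc Z^c)=\mb Z_2$. It is generated by any smooth $j$-disk of hypersurfaces on which the area has a unique and non-degenerate maximum at $S$.
\end{enumerate}
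\end{theorem}
In \cite{MMN} the disk is tangent to the negative eigenspaces. Any other disk as in (2) is homotopic to that one near $S$.

We also use maps from finite complexes which are only flat continuous and have no concentration of mass. By the discretization and interpolation theorems \cite[Section 3]{MN17}, \cite[Section 3]{MN21}, such a map can be made $\mathbf F$-continuous with an arbitrarily small increase of its maximal mass. This can be done relative to a subcomplex on which it is already $\mathbf F$-continuous.

\section{Existence of an essential unstable hypersurface}\label{sec:ess}
In this section we assume (F), and we suppose that no unstable two-sided minimal hypersurface is essential. Fix $A>0$ and $p\ge2$, to be specified later. Let $\mc M$ be the finite set of two-sided minimal hypersurfaces in $\Int U$ of area at most $A$.

\subsection{Barriers around a stable saddle}\label{sub:wall}
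For each stable saddle $\Gamma\in\mc M$ take a bump function $\chi_\Gamma\ge0$ on a small ball centered on $\Gamma$. We choose these balls away from each other and from the other members of $\mc M$. Let $g_\delta$ be $g$ multiplied by all the factors $\exp(-2\delta\chi_\Gamma\dist_\Gamma^2)$. For small $\delta>0$, each such $\Gamma$ is non-degenerate of index one.

Fix one of them. Its constant mean curvature foliation $\{\Gamma_t\}$, with $\Gamma_0=\Gamma$, depends smoothly on $\delta$. Using orthogonal trajectories, write
\[
g_\delta=g_t+\phi^2dt^2,\qquad \partial_t\log dv_{g_t}=-h_\delta(t)\phi,\qquad h_\delta(t)=h_0(t)+\delta t\,b(t,\delta).
\]
Here $b$ is smooth and positive, $h_0'(0)=0$, and $th_0(t)>0$ for $t\ne0$.

Take $\Lambda$ large and then $t_1$ small. On the \emph{slab} $\{|t|\le t_1\}$ choose $\check h(t)$, with $|\check h'|\le1$ and simple zeros at $\pm t_1$, such that
\begin{itemize}
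\item $\check h=h_\delta$ for $|t|\le t_0$, where $t_0\le t_1/2$;
\item $0<\check h/h_\delta\le1$ for $0<|t|<t_1$, and $\check h/h_\delta\le\frac12$ for $|t|\ge\frac34t_1$.
\end{itemize}
There are two cases. If $h_0=O(t^n)$, we take $t_0=t_1/2$. Otherwise $h_0$ vanishes to finite order, so $h_\delta'\ge\Lambda|h_\delta|$ on the slab. We then take $t_0$ small and let $|\check h|$ grow only like $e^{\Lambda|t|}$ for $2t_0\le|t|\le t_1/2$. This gives
\begin{equation}\label{eq:cap}
\check h'\ge\Lambda|\check h|\ \text{ for }|t|\le t_1/2,\qquad \sup|\check h|\le Ct_0 .
\end{equation}

Define $\check g=e^{2v}g_\delta$ by $n\,\partial_tv=(h_\delta-\check h)\phi$ and $v|_\Gamma=0$. Then $v\ge0$, $v=0$ for $|t|\le t_0$, and the new area element of $\Gamma_t$ has logarithmic derivative $-\check h\phi$. The metrics $\check g$ are uniformly bounded in $C^2$. The \emph{walls} $\Gamma_{\pm t_1}$ are strictly stable and minimal for $\check g$. For some $\kappa_0>0$ independent of $t_0$ and $\delta$,
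\begin{equation}\label{eq:slack}
|\Gamma_{\pm t_1}|_{g_\delta}+\kappa_0<|\Gamma_{\pm t_1}|_{\check g}<|\Gamma| .
\end{equation}

\begin{lemma}\label{lem:wall}
One can fix $t_0$ so that, for all small $\delta>0$, the only $\check g$-minimal hypersurfaces in the slab with area at most $A$ and index at most one are $\Gamma$ and the walls.
\end{lemma}
\begin{proof}
Suppose there is another one, $S$, along a sequence $\delta\to0$. In the finite order case we also let $t_0\to0$. By the maximum principle, $t$ vanishes somewhere on $S$. Let $\theta$ be the angle between $S$ and the leaves, and put
\[z=\max_S|t|,\qquad \mc T=\int_S\sin^2\theta .\]
The metric has no mixed terms. Hence, under the flow of $\partial_t$, the area element of $S$ has first derivative $-\check h\phi+O(\sin^2\theta)$ and second derivative $-\check h'\phi+O(|\check h|+\sin^2\theta)$. Let $Q$ be the second variation of $S$ and $\psi$ the normal component of $\partial_t$. The first variation along $t\partial_t$ and the second variation along $\partial_t$ give
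\begin{equation}\label{eq:tilt}
\mc T\le Cz\int_S|\check h|,\qquad Q(\psi)\le\int_S\big(-\check h'\phi+C|\check h|\big).
\end{equation}

We claim that $z^n\le C\mc T$. The set $t(S)$ contains an interval of length $z$. Divide it into $m$ equal parts. Over one of them, $I$, the area of $S$ is at most $A/m$. Let $\zeta(t)$ be a cut-off function supported in $I$ and equal to $1$ on its middle half. For $m=m(A)$ large, the Sobolev inequality \cite{HS} applies to $\zeta$. By the monotonicity formula, $|S\cap\{\zeta=1\}|\ge c|I|^n$. Thus
\[c|I|^{n-2}\le\|\zeta\|^2_{L^{2n/(n-2)}(S)}\le C\int_S|\nabla\zeta|^2\le C|I|^{-2}\mc T,\]
which proves the claim. The constants so far do not depend on $\Lambda$ or $t_1$.

It follows that $z^{n-1}\le C\sup_{|t|\le z}|\check h|$. In the finite order case, \eqref{eq:cap} gives $z\to0$. In the other case $z^{n-1}\le C(z^n+\delta z)$, so $z^{n-2}\le C\delta$, and then $\check h'\ge c\delta$ and $|\check h|\le C\delta z$ on $S$. In both cases $z\to0$ and $\check h'\ge\Lambda|\check h|$ on $S$. As $\Lambda$ is large, \eqref{eq:tilt} yields
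\begin{equation}\label{eq:Qpsi}
Q(\psi)\le-c\,\mc T/z .
\end{equation}

If the curvature of $S$ stayed bounded, $S$ would be a graph over $\Gamma$. Since $|\check h|=o(z)$ on $S$, we have $\mc T=o(z^2)$. Elliptic estimates would then give $t/z\to\pm1$ uniformly on $S$, although $t$ has a zero. So $r=1/\max|A_S|\to0$ along a subsequence. Rescaling by $1/r$ at a point of maximal curvature gives a complete non-flat embedded limit with Euclidean area growth. This limit is unstable \cite{SS}. Hence $\mc T\ge cr^n$, and there is $\xi$, supported in a ball of radius $Cr$, with $|\xi|\le1$ and $Q(\xi)\le-cr^{n-2}$.

The Jacobi operator applied to $\psi$ is, up to sign, the derivative of the mean curvature under the flow of $\partial_t$. It is therefore $O(1/r)$, and $|Q(\xi,\psi)|\le Cr^{n-1}$. By \eqref{eq:Qpsi},
\[Q(\xi)Q(\psi)\ge c\,r^{2n-2}/z>Q(\xi,\psi)^2 .\]
So $S$ has index at least two, a contradiction.
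\end{proof}

\subsection{Closing up the cylindrical ends}
If $\partial U=\emptyset$, put $\mc C(U)=M$. Otherwise write $g=g_t+\phi^2dt^2$ on a contracting collar $\partial U\times[0,\hat t\,]$, so that $\mathfrak h=\partial_t\log dv_{g_t}>0$ for $t>0$. Extend this metric smoothly to $t\le0$, as a product for $t\le-1$. Let $\chi$ increase from $0$ to $1$ on $[0,1]$. For small $\iota>0$, rescale $g_t$ on $\{t\le\iota\}$ so that $\mathfrak h$ is replaced by the positive function $\chi(t/\iota)\mathfrak h+\iota(1-\chi(t/\iota))$.

As $\iota\to0$, the resulting metrics $g^\iota$ converge locally in $C^1$. The limit $\mc C(U)$ contains $U$, has minimal slices for $t\le0$, and has cylindrical ends. Its widths $\omega_p=\omega_p(\mc C(U))$ are the limits of the widths of a compact exhaustion. They satisfy
\begin{equation}\label{eq:widths}
\omega_{p+1}>\omega_p,\qquad \omega_p\le p\,a_0+Cp^{1/(n+1)},
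\end{equation}
where $a_0$ is the largest area of a component of $\partial U$. For $\partial U\ne\emptyset$ this is the cylindrical Weyl law \cite[Section 2.3]{Song}. For $\partial U=\emptyset$ we set $a_0=0$, and \eqref{eq:widths} follows from (F) and \cite[Sections 5 and 6]{MN17}. Indeed, the Lusternik--Schnirelmann argument there involves only hypersurfaces of area at most $\omega_{p+1}+1$.

\begin{lemma}\label{lem:close}
For each $\eta>0$ there are a closed manifold $(\hat M,\hat g)$ and a connected domain $U'\subset\hat M$ with the following properties.
\begin{enumerate}
\item $\hat M\setminus U'$ is connected or empty, and $\partial U'$ is minimal, strictly stable and of area less than $\eta$. We call its components \emph{tips}.
\item The minimal hypersurfaces of area at most $A$ are the tips and those of $\Int U$. Near the latter, and on the slabs and balls of Subsection \ref{sub:wall}, $\hat g=g$.
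\item $|\omega_p(U')-\omega_p|<\eta$, and $U'$ has a Morse function whose level sets have area at most $A_1$, where $A_1$ depends only on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\partial U=\emptyset$, take $\hat M=U'=M$. Otherwise take $l$ large and then $\iota$ small, and keep $g^\iota$ on $\{t\ge-l\}$. Between $t=-l$ and $t=-l-1$ shrink the slices strictly, down to a strictly stable slice of area less than $\eta$. Put $U'=\{t\ge-l-1\}$. Beyond that slice let the slices grow into cones of very large radius, and close up with a large rescaled copy of $U$. Then (1) holds. The widths of $U'$ lie, up to a small error, between those of $\{t\ge-l\}$ and $\{t\ge-l-1\}$ in $\mc C(U)$. Together with the function $t$, this gives (3).

Let $S$ be minimal, of area at most $A$, and not a tip. By the monotonicity formula it misses the large part of $\hat M$. By the maximum principle it is not contained in the foliated region, so it meets $U\setminus\{t<\hat t\,\}$. By monotonicity again, it lies in $\{t>1-l\}$.

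Suppose that such an $S$ meets $\{t\le\iota\}$ for a sequence $\iota\to0$. A limit is a stationary varifold in $\mc C(U)$, integral by \cite[Proposition 3]{Song}. Its support is compact and connected, and meets both $\{t\le0\}$ and $\{t=\hat t\,\}$. At a minimum of $t$ it touches a minimal slice from one side. By \cite[Theorem 4]{Wh} that slice is a connected component of the support, a contradiction. This proves (2).
\end{proof}

\subsection{Deleting the unstable cells}
Fix $\eta<\kappa_0/10$. Apply the perturbation $g_\delta$ to $\hat g$. For each stable saddle in $\mc M$, extend the function $v\ge0$ to $\hat M$ as follows. Let it vanish near the tips. Let it increase steeply across collars of the tips and of the slab, so that these collars are contracting. Elsewhere let it be a fixed function plus a very large constant. By the monotonicity formula and the maximum principle, every $\check g$-minimal hypersurface of area at most $A$ is a tip or lies in the slab.

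Now take $g'$ very close to $g_\delta$, such that Theorem \ref{thm:MMN} holds for $g'$ and for each metric $e^{2v}g'$. Let $\mc Z^c$ and $\check{\mc Z}^c\subset\mc Z^c$ be the corresponding sublevel sets. Tips, stable saddles and walls are non-degenerate, so they persist. We keep their names and adjust the leaves $\Gamma_t$ accordingly.

We recall Sharp's compactness theorem \cite{Sh}. Hypersurfaces of bounded area and index in converging metrics subconverge to a minimal hypersurface with multiplicity. The convergence is smooth if the multiplicity is one. Otherwise the two-sided cover of the limit has a positive Jacobi field. By Lemmas \ref{lem:core} and \ref{lem:close}, a cell of $g'$ with area at most $A-1$ and index at most $p+2$ is therefore the union of some tips and of a part which is
\begin{itemize}
\item a small graph over an unstable $\Gamma\in\mc M$ (\emph{unstable type}), or
\item empty, or close to a multiple of a stable saddle and contained in its region $\{|t|<t_0\}$ (\emph{stable type}).
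\end{itemize}
Likewise, by Lemma \ref{lem:wall}, the cells of $e^{2v}g'$ of index at most one in this range of areas are unions of tips, walls and $\Gamma$. In particular, the cells of stable type and index zero form the set $\mc O=\{0,\partial U'\}$. Those of index one are the boundaries of the two sides of a stable saddle in $U'$.

\begin{lemma}\label{lem:X}
There is a direct system of spaces $X^c$, $c<A-1$, with compatible maps $\mc Z^c\to X^c\to\mc Z^{c+\eta}$, for which Theorem \ref{thm:MMN} holds in degrees at most $p$ with only the cells of stable type. Moreover $X^c=\mc Z^c$ unless $c$ is within $2\eta$ of the area of an unstable member of $\mc M$.
\end{lemma}
\begin{proof}
Take one Gromoll--Meyer neighborhood for each boundary consisting of an unstable $\Gamma\in\mc M$ and tips. Group these by the $\hat g$-area of that boundary, and choose disjoint short intervals $[a,b]$ around these areas. Let $W$ be the disjoint union of one group. Subsection \ref{sub:ess}, applied to $g'$, gives a map $W\to\mc Z$. Let $W^c$ be the preimage of $\mc Z^c$. For $g'$ close enough to $\hat g$, all critical values on $W$ lie in $(a,b)$. Hence $H_*(W^b,W^a)=H_*(W,W^-)=0$.

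For $c\in[a,b]$ let $X^c$ be the double mapping cylinder of $\mc Z^c\leftarrow W^c\to W^b$. For all other $c$ let $X^c=\mc Z^c$. The maps $\mc Z^a\to X^a$ and $X^b\to\mc Z^b$ are homology isomorphisms. Within $[a,b]$, the group $H_*(X^{c'},X^c)$ is the relative homology of the map $(W^{c'},W^c)\to(\mc Z^{c'},\mc Z^c)$. Across a cell of unstable type it vanishes in degrees at most $p$, because the descending disk in $W$ maps to the generator. Across a cell of stable type it equals $H_*(\mc Z^{c'},\mc Z^c)$.
\end{proof}

\subsection{Counting stable saddles}
\begin{proposition}\label{prop:one}
$\Int U$ contains at most one stable saddle.
\end{proposition}
\begin{proof}
Suppose that $\Sigma,\Sigma'$ are two of them, and take $A>|\Sigma|+|\Sigma'|+A_1+3$.

For a stable saddle $\Gamma\in\mc M$ and $|s|\le t_1$, let $\gamma_\Gamma(s)\subset U'$ be the region below $\Gamma_s$. By Lemma \ref{lem:X}, $H_0(X^c,\mc O)=0$ for $c>\eta$. So $\partial\gamma_\Gamma(\pm t_1)$ is joined to $\mc O$ by a path of mass less than $|\Gamma_{\pm t_1}|+3\eta$. Lift these paths to sets and intersect with $U'$. This extends $\gamma_\Gamma$ to $s\in[-1,1]$, with endpoints in $\{\emptyset,U'\}$, and on the two new pieces the perimeter relative to $U'$ obeys the same bounds. Put
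\[\gamma^+_\Gamma=\partial\gamma_\Gamma,\qquad \gamma^-_\Gamma=\partial(U'\setminus\gamma_\Gamma).\]
By \eqref{eq:slack}, these paths generate the index one cells of stable type.

\medskip
\noindent\emph{Claim. For $\eta<c<A-1$ there are homomorphisms $\lambda_\Gamma:H_1(X^c,\mc O)\to\mb Z_2$ such that, for every path $\gamma_{\Gamma'}^\pm$ in $\mc Z^c$, we have $\lambda_\Gamma(\gamma^\pm_{\Gamma'})=1$ if and only if $\Gamma'=\Gamma$.}

\medskip
We let $c$ increase. Initially the group is zero. A cell of index one adds the free generator $\gamma_{\Gamma'}^\pm$. A cell $S$ of index two, near a multiple of $\Gamma'$, kills the boundary $\partial D$ of a small disk through $S$. Other cells have no effect. It suffices to show, for $c$ slightly less than $|S|$, that $\partial D$ is homologous in $(\mc Z^c,\mc O)$ to a sum of an even number of paths $\gamma^\pm_{\Gamma'}$.

Use the metric $e^{2v}g'$ associated with $\Gamma'$. Since $v=0$ near $S$, the loop $\partial D$ lies in $\check{\mc Z}^c$. By Theorem \ref{thm:MMN} it is homologous there to a sum of \emph{edges}
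\[\{\Gamma'_s+Z\}_{|s|\le t_1},\qquad Z\text{ a union of walls and tips}.\]
Exactly one endpoint of each edge contains the wall $\Gamma'_{t_1}$. The sum is closed, so the number of edges is even.

Join each endpoint to $\mc O$ by sliding its walls simultaneously along $\gamma_{\Gamma'}$ to $s=\pm1$. These extra paths cancel in the sum. If $Z$ contains no wall, the extended edge is $\gamma^\pm_{\Gamma'}$. Otherwise it lies in the image of a box under the map
\[(s,s_-,s_+)\mapsto\partial\big(\gamma_{\Gamma'}(s)\,\triangle\,\gamma_{\Gamma'}(s_-)\,\triangle\,\gamma_{\Gamma'}(s_+)\,\triangle\,\Omega_0\big).\]
Here $|s|\le1$, $\pm s_\pm\in[t_1,1]$, $\Omega_0\in\{\emptyset,U'\}$, and a wall absent from $Z$ is omitted. By \eqref{eq:slack}, the $g'$-mass on this box is less than the $e^{2v}g'$-mass of $\Gamma'+Z$, hence less than $c$. Within the box, the extended edge is homotopic to the side $s_\pm=\pm1$, which is one of $\gamma^\pm_{\Gamma'}$. The claim follows.

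\medskip
One of $\gamma_\Sigma$, $\gamma_{\Sigma'}$, or a concatenation of the two, is a closed loop of sets. Intersecting it with the sublevel sets of the Morse function in Lemma \ref{lem:close} contracts its boundary within $\mc Z^{A-2}$. But $\lambda_\Sigma$ or $\lambda_{\Sigma'}$ is non-zero on this loop, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ess}]
If there is a stable saddle $\Sigma$ in $\Int U$, then $|\Sigma|>a_0$. By \eqref{eq:widths} we can choose $p\ge2$ such that $\omega_p$ is not a multiple of $|\Sigma|$. If there is none, take $p=2$. Let $A=\omega_p+3$. Choose $\theta$ small, and then $\eta\ll\theta/p$. Let $a$ and $b$ be within $\theta/2$ of $\omega_p-\theta$ and $\omega_p+\theta$ respectively. By Proposition \ref{prop:one}, no cell of stable type has area in $[a,b]$. So Lemma \ref{lem:X} gives $H_j(\mc Z^b,\mc Z^a)=0$ for $j\le p$. By the Gysin sequence, the same holds for the double covers $\tilde{\mc Z}^c$, which consist of sets.

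Let $\mc B^c$ be the space of subsets of $U'$ of relative perimeter less than $c$. Its quotient $\mc R^c$ by complementation is a sublevel set in the space of relative cycles. The inclusion $\mc B^c\to\mc B^{c+\eta}$ factors through $\tilde{\mc Z}^{c+\eta}$, the second map being intersection with $U'$. Hence, for $j\le p$, classes in $H_j(\mc B^b,\mc B^a)$ die when both levels are raised by $\eta$. Now use the exact sequence
\[H_j(\mc B^b,\mc B^a)\to H_j(\mc R^b,\mc R^a)\to H_{j-1}(\mc R^b,\mc R^a).\]
By induction on $j$, classes in $H_j(\mc R^b,\mc R^a)$ die when the levels are raised by $(j+1)\eta$.

A $p$-sweepout of $U'$ of mass less than $\omega_p+\theta$ carries a $p$-cycle on which the $p$-th power of the degree one cohomology generator is non-zero. By the above, this cycle is homologous to one of mass less than $\omega_p-\theta+(p+1)\eta$. The new cycle is again a $p$-sweepout, which contradicts Lemma \ref{lem:close}(3).
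\end{proof}

\section{Doubling an essential hypersurface}\label{sec:double}
Let $\Sigma$ be as in Theorem \ref{thm:double}. We identify $\Sigma_k$ with $\Sigma$ and use Fermi coordinates $(x,t)$ around $\Sigma_k$. By construction, its mean curvature $H_k$ lies in $F_k=b_kE_0$, for smooth positive functions $b_k$ with $b_0=1$. For $\lambda\in F_k$ put
\[\mc A_\lambda(S)=\int_S(1+t\lambda(x)).\]
Then $\Sigma_k$ is critical for $\mc A_{\lambda_k}$ with $\lambda_k=-H_k$. The second variation is $Q_k(\phi)=-\int\phi L_k\phi$, where $L_k=\Delta_{\Sigma_k}+V_k$ and $L_0=L$.

Let $\mathsf G$ be the fundamental solution of $-\Delta$ on $\mb R^n$. Let $\mc K$ be the catenoid with ends $t=\pm(1-\kappa\mathsf G(x)+O(|x|^{4-3n}))$; this defines $\kappa>0$. We use four scales $\e\ll\tau\ll\rho\ll\ell$:
\[\kappa\e^{n-2}=N^{-1},\qquad\tau=N^{-1/(n-1)},\qquad\rho=\ell e^{-\sqrt{\log N}},\qquad\ell=N^{-1/n}.\]
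Two sheets $t=\pm\e u$ match catenoids $\e u_i\mc K$ at points $y_i$ when $L_ku=N^{-1}\sum u_i^{n-1}\delta_{y_i}$ and $u_i$ is the regular part of $u$ at $y_i$. We first modify this equation for small and large $u$, to obtain a globally defined energy.

\subsection{The model energy}
Let $J$ be large and $A_0=\sup|V|+2$. Let $\varsigma$ be smooth and convex, with $\varsigma(s)=0$ for $s\le0$ and $\varsigma(s)=s-\frac12$ for $s\ge1$. We make three choices.
\begin{itemize}
\item $\beta$ vanishes on $[1/J,J]$, and $\beta'(s)=A_0\big(\varsigma(s-J)-J^{-1}\varsigma(1-Js)\big)$.
\item $\mathsf q$ is an increasing diffeomorphism of $\mb R$ onto a bounded interval $(q_-,q_+)$ with $q_->0$. It has bounded derivative and equals $s^{n-1}$ on $[1/J,J]$. Its inverse has a primitive $\vartheta$, equal to $\frac{n-1}nq^{n/(n-1)}$ near $q=1$. We arrange that $\vartheta\to+\infty$ at $q_\pm$.
\item $E\supset E_0$ is the sum of so many of the first eigenspaces of $-L$ that $\Pi=P_Ee^{L/J}$ satisfies $\|\Pi-e^{L/J}\|_{C^0\to C^0}\le1/J$. Here $P_E$ is the orthogonal projection.
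\end{itemize}

\begin{lemma}\label{lem:J}
There is $c_0>0$ such that the following holds for all large $J$. Let $\mu$ be a probability measure with bounded density, and let $u$ be a bounded solution of
\begin{equation}\label{eq:limit}
Lu=\mathsf q(u)\mu+\Pi\beta'(\Pi u),\qquad\nabla u=0\quad\mu\text{-a.e.}
\end{equation}
Then $u$ and $\Pi u$ take values in $[c_0,1/c_0]$, and $\mu\le1/c_0$.
\end{lemma}
\begin{proof}
Put $h=Vu-\Pi\beta'(\Pi u)$. Since $\Delta u=0$ a.e.\ on $\{\nabla u=0\}$, we have $\mathsf q(u)\mu=h$ where $\mu>0$, and $|\Delta u|\le|h|$.

Take any sequence of solutions with $J\to\infty$, and let $m=\|u\|_\infty+1/J$. Then $|h|\le Cm$. Along a subsequence, $u/m\to\hat u$ in $C^1$ and $1/(Jm)\to\hat s$, with $\|\hat u\|_\infty+\hat s=1$. Also
\[h/m\to\hat h=V\hat u+A_0(P_--P_+)\]
uniformly, where $P_\pm\ge0$ come from the two terms of $\beta'$. We have $P_+\le\max(\hat u,0)$, and $P_-=\hat s/2-\hat u$ on $\{\hat u\le0\}$. If $\hat s=0$, then $P_-=0$ on $\{\hat u\ge0\}$.

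On $\{u<0\}$ we have $\mathsf q(u)/m\le J^{2-n}\to0$. So $\Delta\hat u=-\hat h<0$ on $\{\hat u<0\}$, and therefore $\hat u\ge0$.

Suppose $m\to0$. Then $\mathsf q(u)/m\le m^{n-2}\to0$ and $P_+=0$, so $L\hat u=-A_0P_-$. Test this with the first eigenfunction. As $\Sigma$ is unstable, $\hat u=0$ and $P_-=0$. Then $\hat s=0$, a contradiction.

Hence $\hat s=0$ and $|\Delta\hat u|\le C\hat u$, so $\hat u>0$. Suppose $m\to\infty$. Since $\min(cm,J)^{n-1}\le\int\mathsf q(u)\mu\le Cm$, we get $J/m\to0$. Then $\hat h=(V-A_0)\hat u<0$, whereas $h>0$ where $\mu>0$.

So $u$ and $\Pi u$ subconverge uniformly to a positive function, and $\mu\le|h|/\mathsf q(u)$ stays bounded. This proves the lemma.
\end{proof}

Fix such a $J>4/c_0$. Let $\mc P$ be the compact set of probability measures $\mu\le1/c_0$ for which $Lu=\mu u^{n-1}$ has a solution with $u,\Pi u\in[c_0,1/c_0]$.

Let $E^k$ be the spectral subspace of $L_k$ continuing $E$, and let $a_k\in E^k$ be the projection of $a\in E$. Let $G_k$ be the Green's function of $-L_k$ on $(E^k)^\perp$. It has the singularity of $\mathsf G$ along the diagonal. In normal coordinates at the pole,
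\begin{equation}\label{eq:G}
|\nabla^j(G_k-\mathsf G)|\le C_j|x|^{4-n-j}(1+|\log|x||),\qquad j\ge1 .
\end{equation}
Moreover $\Delta_xG_k$, $\partial_kG_k$ and, in a chart, $(\nabla_x+\nabla_{x'})G_k$ are $O(\dist(x,x')^{2-n})$.

For $q\in(q_-,q_+)^N$ and distinct points $y_i\in\Sigma$ with distances $d_{ij}$, define
\[
\mc H(k,a,q,y)=\frac1{N^2}\sum_{i<j}q_iq_jG_k(y_i,y_j)+\frac1N\sum_i\big(\vartheta(q_i)-q_ia_k(y_i)\big)-\frac12Q_k(a_k)-\int_\Sigma\beta(\Pi a).
\]
Put $u=a_k-N^{-1}\sum_jq_jG_k(\cdot,y_j)$. Let $u^i$ be the same expression without the term $j=i$, and let $u_i=u^i(y_i)$. Let $\bar u$ be $u$ with $G_k$ replaced by $\min(G_k,\tau^{2-n})$. Then
\begin{equation}\label{eq:dH}
N\partial_{q_i}\mc H=\mathsf q^{-1}(q_i)-u_i,\qquad N\nabla_i\mc H=-q_i\nabla u^i(y_i).
\end{equation}
The equation $\partial_a\mc H=0$ says that $L_ku=N^{-1}\sum q_i\delta_{y_i}+\alpha$. Here $\alpha\in E^k$ represents the derivative of $\int\beta(\Pi a)$, so $\alpha=\Pi\beta'(\Pi a)$ when $k=0$.

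The form $Q_0(a)+A_0\|\Pi a\|_{L^2}^2$ is diagonal in the eigenfunctions, with positive entries. So we can fix a large ball $B\subset E$ on whose boundary $\mc H$ decreases strictly in the outward direction, for all small $k$ and all $N,q,y$.

Let $\mc V(K,\eta)$ be the set of configurations $y$ such that
\[d_{ij}\ge\frac\rho K,\qquad\max_i\frac1N\sum_{j\ne i}d_{ij}^{1-n}\le K,\qquad\dist\Big(\frac1N\sum_i\delta_{y_i},\mc P\Big)\le\eta,\]
the last distance being the Kantorovich distance.

\begin{lemma}\label{lem:sizes}
Given $K$, there is $\eta>0$ such that the following holds for large $N$, $|k|\le\eta$ and $y\in\mc V(K,\eta)$. The function $\mc H(k,\cdot,\cdot,y)$ has exactly one critical point with $\bar u,\Pi a\in[c_0/2,2/c_0]$. The linearization of $(\partial_a\mc H,N\partial_q\mc H)$ there has a uniformly bounded inverse on $E\times\ell^\infty$.
\end{lemma}
\begin{proof}
We argue along a sequence with $\eta\to0$ and $N\to\infty$, whose empirical measures converge to some $\mu\in\mc P$. The positive solution $u_\infty$ of $Lu=\mu u^{n-1}$ is unique, by the argument of \cite{BO}. The operator $-L+\mu u_\infty^{n-2}$ is non-negative with kernel $\mb Ru_\infty$. Hence $-L+(n-1)\mu u_\infty^{n-2}$ is positive.

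For bounded $a$ and $q$, the functions $\bar u$ are uniformly Lipschitz, and $u_i-\bar u(y_i)\to0$. Consider points $(a,q)$ for which $\bar u\to u_\infty$. An approximate kernel element of the linearization, of norm one, would converge to a non-zero solution of $L\phi=(n-1)\mu u_\infty^{n-2}\phi$. So the inverse is bounded. The point $a=P_Eu_\infty$, $q_i=u_\infty(y_i)^{n-1}$ solves the equations up to $o(1)$, and the inverse function theorem gives a locally unique solution near it. Any solution in the stated range has $\bar u\to u_\infty$, so it is this one.
\end{proof}

We denote the critical value by $\mc H_*(k,y)$. At this critical point $q_i=u_i^{n-1}$ and $\alpha=0$. Substituting the equations gives $\mc H_*=(\frac12-\frac1n)N^{-1}\sum u_i^n$.

\subsection{Critical points of bounded index}
\begin{proposition}\label{prop:sep}
Given $D$, there is $K$ such that the following holds for large $N$, small $k$ and $a\in B$. Let $R'$ be a smooth symmetric function on $\Sigma^N$ with $|\nabla_iR'|\le1/N$ and $\nabla^2R'\le1/N$. Let $(q,y)$ be a critical point of $\mc H(k,a,\cdot,\cdot)+R'$ whose Hessian in $y$ has index at most $D$. Then $d_{ij}\ge\rho$ for all $i\ne j$, and after deleting at most $K\log N$ points the rest are $\ell/K$-separated. In particular, after enlarging $K$, we have $N^{-1}\sum_{j\ne i}d_{ij}^{1-n}\le K$ for all $i$.
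\end{proposition}
\begin{proof}
Multiply the function by $N^2$. Its Hessian in $y$ is at most $\mathsf H+CN$, where $\mathsf H$ is the Hessian of $\sum_{i<j}q_iq_jG_k(y_i,y_j)$. Put
\[d_i=\min_{j\ne i}d_{ij},\qquad r=\min_id_i,\qquad\Phi=N+\max_i\sum_{j\ne i}d_{ij}^{2-n}.\]

\emph{Step 1: few points have a close neighbor.} The $2n\times2n$ block of $\mathsf H+CN$ belonging to a pair $i,j$ has trace at most $C\Phi$, since $\Delta G_k=O(\dist^{2-n})$. For small $d_{ij}$ it has an off-diagonal entry of size at least $cd_{ij}^{-n}$. So it has an eigenvalue below $-cd_{ij}^{-n}$ as soon as $d_{ij}\le s_0:=c\,\Phi^{-1/n}$.

Let $s\le s_0$. The blocks coupling two pairs at distance at least $C_1s$ are $O((C_1s)^{-n})$. For $C_1$ large, there cannot be $D+1$ pairs with $d_{ij}\le s$ at mutual distances at least $C_1s$. Thus the points with $d_i\le s$ lie in $D$ balls of radius $Cs$, and at most $C$ points have $d_i\in(s/2,s]$. Hence
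\begin{equation}\label{eq:count}
\#\{i:d_i\le s\}\le C\big(1+\log(s/r)\big)\qquad\text{for }r\le s\le s_0 .
\end{equation}

\emph{Step 2: $r\ge\rho$.} Suppose not, and put $\Lambda=e^{\sqrt{\log N}/n}$ and $m=\log N$. By packing, $\Phi\le Cr^{2-n}N^{2/n}$, so $s_0\ge cr(\ell/r)^{2/n}\ge\Lambda r$. By \eqref{eq:count}, at most $m$ points have $d_i\le\Lambda r$.

Work in a chart centered at a point of the closest pair. For some $T$ between $\Lambda^{1/4}r$ and $2\Lambda^{1/4}r$, a shell of width $T/4m$ outside the ball $B_T$ contains no point. Let $I$ index the points in $B_T$, so $|I|\le m$. On $B_T$, the outer potential $\Psi=\sum_{j\notin I}q_jG_k(\cdot,y_j)-Na_k$ satisfies
\[|\nabla\Psi|+|\nabla^2\Psi|\le C\big(m(T/m)^{-n}+(\Lambda r)^{-n}\log N+N\big)\le\Xi:=Cm^{n+1}T^{-n}.\]

Move the points of $I$ with velocities $X_i=y_i-\bar y$, where $\bar y$ is chosen so that $\sum_Iq_iX_i=0$. Each pair in $I$ contributes at most $-cd_{ij}^{2-n}$ to the derivative, so together they contribute at most $-cr^{2-n}$. The potential $\Psi$ contributes $O(mT^2\Xi)=o(r^{2-n})$.

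It remains to estimate the contribution of $R'$. Compare $y$ with the configuration in which $y_i$ and $y_j$ are exchanged. Symmetry and the Hessian bound give
\[N^2(\nabla_iR'-\nabla_jR')\cdot(y_i-y_j)\le CNT^2 .\]
So $R'$ contributes at most $CNmT^2+CN|\sum_IX_i|$. By \eqref{eq:dH}, $N|q_i-q_j|\le C(mr^{2-n}+T\Xi)$ on $I$. Therefore $N|\sum_IX_i|\le CmT(mr^{2-n}+T\Xi)$. Both terms are $o(r^{2-n})$. The total derivative is negative, a contradiction.

\emph{Step 3.} By \eqref{eq:count} and Step 2, all but $C\log N$ points are $s_0$-separated. Hence
\[\Phi\le N+C\rho^{2-n}\log N+Cs_0^{2-n}N^{2/n}\le2N+C\Phi^{1-2/n}N^{2/n}.\]
So $\Phi\le CN$ and $s_0\ge c\ell$. The last assertion follows because $\rho^{1-n}\log N=o(N)$.
\end{proof}

\subsection{The reduced area and its extension}
The following is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:glue}
Given $K$, there are $\eta,\sigma>0$ such that the following holds for large $N$. For $|k|\le\eta$ and $y\in\mc V(K,\eta)$ there is an embedded hypersurface $S(k,y)$, made of two copies of $\Sigma$ joined by necks at the $y_i$. It depends smoothly on $(k,y)$ and not on the labelling, and it tends to $2\Sigma_k$ uniformly as $N\to\infty$. It is minimal whenever $(k,y)$ is a critical point of
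\[|S(k,y)|=2f(k)-2\e^2\big(\mc H_*(k,y)+R(k,y)\big).\]
The function $R$ defined by this formula satisfies
\begin{equation}\label{eq:R}
|R|\le N^{-\sigma},\quad|\nabla_iR|\le N^{-1-\sigma}\rho,\quad\|\nabla_y^2R\|\le N^{-1-\sigma},\quad|\partial_kR|+N|\partial_k\nabla_iR|\le1 .
\end{equation}
\end{proposition}

Let $D=\dim E_0+\dim E$, and let $K$ be given by Proposition \ref{prop:sep}. Apply Proposition \ref{prop:glue} with a large multiple $K'$ of $K$, and put $\mc V_1=\mc V(2K,\eta/2)$. Embed $\Sigma$ isometrically in a Euclidean space. In the manner of the $C^{1,1}$ extension formulas of \cite{ALM}, define
\[\tilde R(k,y)=\min_{z\in\mc V_1}\Big(R(k,z)+\nabla R(k,z)\cdot(y-z)+N^{-1-\sigma/2}|y-z|^2\Big),\]
with $\tilde R=0$ if $\mc V_1$ is empty. This function is symmetric and semiconcave. Near $\Sigma^N$ it satisfies
\begin{equation}\label{eq:Rt}
|\tilde R|+|\partial_k\tilde R|\le C,\qquad|\nabla_i\tilde R|\le CN^{-1-\sigma/2},\qquad\nabla_y^2\tilde R\le CN^{-1-\sigma/2}.
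\end{equation}

\begin{lemma}\label{lem:ext}
For large $N$, $\tilde R=R$ on $\mc V_1$.
\end{lemma}
\begin{proof}
For $y,z\in\mc V_1$ we must show that $R(y)$ is at most the expression in parentheses. If $|y-z|^2\ge c\eta^2N$, with $c$ a small constant, this follows from the first two bounds in \eqref{eq:R}. Otherwise we join $z$ to $y$ by a path. Put $\rho'=\rho/2K$.

First move every $z_i$ with $\dist(y_i,z_i)\le\rho'/10$ to $y_i$ along a geodesic, obtaining a configuration $z'$. By the Hessian bound, $R$ changes by the corresponding linear terms, up to $CN^{-1-\sigma}|y-z|^2$.

For each remaining $i$, the ball of radius $\rho'/3$ about $y_i$ contains at most one point of $z'$. So we can choose $w_i$ at distance $\rho'/4$ from $y_i$ and at distance at least $\rho'/20$ from $z'$. Move these points one at a time from $z_i$ to $w_i$, along paths of length at most $C|y_i-z_i|$ which stay $\rho'/100$ away from the other points. Then move each $w_i$ to $y_i$. For each such $i$, both the change in $R$ and the linear term are at most
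\[CN^{-1-\sigma}\rho\,|y_i-z_i|\le CN^{-1-\sigma}|y_i-z_i|^2 .\]

At any time, all points but one are within $\rho'/4$ of their position in $y$ or in $z$. So the path stays in $\mc V(K',\eta)$, where \eqref{eq:R} holds. Summing the errors proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:double}}
Take a Gromoll--Meyer neighborhood $W\subset\{|k|<\eta\}$. Let $\Theta$ be smooth and unbounded above, with $\Theta'>0$. We require $\Theta(s)=s$ for $s\le(4/c_0)^n+1$ and $\Theta'(s)\le C/s$ for large $s$. Let $R'$ be a mollification of $\tilde R$ by a radial kernel. Let $Y$ be the space of pairs $(q,y)$, and consider
\[\mc F=-f(k)+\e^2\,\Theta(\mc H+R')\qquad\text{on }W\times B\times Y .\]
This function is proper and bounded below. Since $|\partial_k\mc H|\le C(1+|\mc H|)$, we have $|\partial_k\mc F+\nabla f|\le C\e^2$.

Thus $\mc F$ decreases along $\nabla f$ near $\partial W$, and along the outward normal of $\partial B$. It has a negative pseudo-gradient flow whose exit set is $(W^+\times B\cup W\times\partial B)\times Y$. Take a compact sublevel set containing $W\times B\times\{\mathrm{pt}\}$. Its homology relative to the exit set maps onto $H_*((W,W^+)\times(B,\partial B))$. As $\Sigma$ is essential, this group is non-zero in some degree at most $D$. Apply the Morse inequalities \cite{Con} to Morse approximations of $\mc F$. We obtain an interior critical point of $\mc F$ of index at most $D$.

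By \eqref{eq:Rt}, Proposition \ref{prop:sep} applies. These critical points therefore stay in a compact set as $R'\to\tilde R$, and we let $(k,a,q,y)$ be a limit. It satisfies the conclusions of that proposition and is critical for $\mc H$ in $(a,q)$. Also
\[|\nabla f(k)|\le C\e^2,\qquad|\nabla u^i(y_i)|\le CN^{-\sigma/2}.\]

Now let $N\to\infty$. Then $k\to0$. Along any subsequence we may assume that the empirical measures converge to some $\mu$ with bounded density, and that $\bar u\to u_\infty$ uniformly. Separation gives $N^{-1}\sum_{0<d_{ij}<s}d_{ij}^{1-n}\le Cs+o(1)$ for each $i$. So $\nabla u^i(y_i)-\nabla u_\infty(y_i)\to0$ uniformly, and $(u_\infty,\mu)$ solves \eqref{eq:limit}. By Lemma \ref{lem:J}, $\mu\in\mc P$ and $u_\infty,\Pi u_\infty\in[c_0,1/c_0]$.

Hence, for all large $N$, the configuration $y$ is interior to $\mc V_1$, the pair $(a,q)$ is the critical point of Lemma \ref{lem:sizes}, and $\Theta'=1$ there. A limit of gradients of mollifications is a supergradient of $\tilde R$. By Lemma \ref{lem:ext} it restricts to $dR$ on $W\times\Sigma^N$. So $(k,y)$ is a critical point of $f-\e^2(\mc H_*+R)$, and $S_N=S(k,y)$ is minimal. Since $k\to0$, we have $S_N\to2\Sigma$. \qed

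\section{Proof of the main theorem}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{main}]
If the conclusion fails, then (F) holds. Theorem \ref{thm:ess} gives an essential unstable hypersurface $\Sigma$. Theorem \ref{thm:double} gives connected embedded minimal hypersurfaces $S_N$ with $|S_N|\to2|\Sigma|$. The first Betti number of $S_N$ is at least $N-1$, so infinitely many of them are distinct. This contradicts (F). Finally, if $H^1(M;\mb Z_2)=0$, then every closed hypersurface separates and is two-sided.
\end{proof}

\appendix
\section{The gluing construction}\label{app}
We prove Proposition \ref{prop:glue}. We write $X\lesssim Y$ if $X\le C_\nu N^\nu Y$ for every $\nu>0$. Thus logarithms and powers of $\ell/\rho$ are ignored. Let $u$, $u_i$ and $q_i=u_i^{n-1}$ be given by Lemma \ref{lem:sizes}. Near $y_i$ we use normal coordinates $x$ of $\Sigma_k$. Let $r$ be the distance to the nearest $y_i$, truncated at $\rho/4K$, and put $w=\e^{n-1}r^{-n}$. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and supported in $[0,2]$.

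\subsection{The approximate solution}
Put $\xi_i=u-u_i+N^{-1}q_i\mathsf G$. By \eqref{eq:G} and the separation of the points, for $\e\le r\le2\tau$ we have
\begin{equation}\label{eq:xi}
|\xi_i|\lesssim r,\qquad|\nabla\xi_i-\nabla u^i(y_i)|\lesssim r,\qquad|\nabla^2\xi_i|+r|\nabla^3\xi_i|\lesssim1 .
\end{equation}
The upper end of $\e u_i\mc K$ has height $\e(u_i-N^{-1}q_i\mathsf G)+e_i$, where $e_i=O(\e^{3n-3}r^{4-3n})$. Fix $C_0$ large. Let $S_0$ agree with $\e u_i\mc K$ for $r\le2C_0\e$, and for $r\ge C_0\e$ with the two graphs
\[t=\pm\Big(\e u+\sum_i\chi(r/\tau)\,e_i-\sum_i\chi(r/2C_0\e)\,\e\xi_i\Big).\]
Each summand is taken near its own point $y_i$. The height in parentheses is at least $c\e$, so $S_0$ is embedded.

We displace $S_0$ by a function $\phi$ along a transversal field. This field is the Euclidean normal for $r\le2C_0\e$ and is $\pm\partial_t$ for $r\ge4C_0\e$. Let $\Omega$ be the region between the sheets of the resulting hypersurface $S$. We impose the constraints
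\[I_0(S)=\Big(\int_St\varphi\Big)_{\varphi\in F_k}=0,\qquad I_i(S)=\int_\Omega\chi(|x|/C_0\e)\,x\,dx\,dt=0 .\]
We ask that $S$ be critical for $\mc A_{\lambda_k+\lambda'}+\sum c_i\cdot I_i$, where $\lambda'\in F_k$ and $c_i\in\mb R^n$. Write the Euler--Lagrange equation and the constraints together as $\mc N(\phi,\lambda',c)=0$.

Let $\|\cdot\|_0$ be the supremum of $w^{-1}$ times the $C^{0,1/2}$ norm at scale $r$. We measure the unknowns by
\[\sup\frac{|\phi|}\e+\sup\frac{|\nabla\phi|}{\e+rw}+\|\nabla^2\phi\|_0+\frac{|\lambda'|}\e+\e^2\max_i|c_i| .\]
We measure the values of $\mc N$ by $\|\cdot\|_0$, $|I_0|/\e$ and $\max|I_i|/\e^{n+2}$.

For a graph $t=v(x)$, the Euler--Lagrange operator is
\begin{equation}\label{eq:EL}
\lambda'-L_kv+\mc Q(\nabla v,\nabla^2v)+O\big(v^2+|\lambda'v|+|v||\nabla^2v|+|\nabla v|^2\big).
\end{equation}
Here $\mc Q=O(|\nabla v|^2|\nabla^2v|)$ is the nonlinear part of the minimal surface operator in $\Sigma_k\times\mb R$. On the necks, the metric rescaled by $1/\e$ is within $O(\e)$ of the Euclidean one. It follows that, on a ball of fixed radius, the derivatives of $\mc N$ of each order are $\lesssim1$.

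We claim that $\|\mc N(0)\|\lesssim\e$. The last term of \eqref{eq:EL} is $\lesssim\e w$, and $L_ku=0$ away from the $y_i$. For $r\ge\tau$, the terms $\mc Q$ and $L_k(\chi e_i)$ are $\lesssim\e^2w$. For $r\le\tau$, they cancel on the Euclidean catenoid. By \eqref{eq:xi}, adding $\e\xi_i$ and changing the metric alters them by $\lesssim\e w$. For $r\le4C_0\e$ the rescaled hypersurface is within $\lesssim\e$ of a catenoid. Finally $I_i(S_0)=0$, and $I_0(S_0)=O(\e^2)$ by the symmetry $t\mapsto-t$.

\subsection{The linearized problem}
We use the following property of the catenoid \cite{FP,KP}. For $0<\nu<n-2$, its Jacobi operator is Fredholm of index zero from the H\"older space of weight $|x|^{2-n+\nu}$ to that of weight $|x|^{-n+\nu}$. Its kernel and cokernel are spanned by the horizontal translations. These pair non-degenerately with the functions $\chi x$ in $I_i$. So the problem with the multiplier $c_i$ and the constraint $I_i$ is uniquely solvable on the catenoid.

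We construct an approximate right inverse of $D\mc N(0)$. Take data of norm one, and put $r_1=\sqrt{\e\tau}$.

\emph{Necks.} Cut off the source at $r_1$, solve on each catenoid with the prescribed value of $I_i$, and cut off the solution at $\tau$. The result is $\lesssim r^2w$, with the corresponding derivative bounds. By \eqref{eq:EL}, replacing the catenoid operator by the true one causes an error $O(N^{-c})$. The contribution to $I_0$ is also $O(N^{-c})$. There remains a source of norm $\lesssim1$, supported on the two sheets in $\{r\ge r_1\}$.

\emph{Sheets.} Summing over the separated points, the potential $P$ of such a source satisfies
\begin{equation}\label{eq:pot}
|P|\lesssim\e,\qquad|\nabla P|\lesssim\e+\e^{n-1}\max(r,r_1)^{1-n},\qquad|\nabla^2P|\lesssim\e^{n-1}\max(r,r_1)^{-n}.
\end{equation}
Write the variation of the two heights as $\psi\pm\omega$, and split the source into parts $f_1,f_2$ accordingly. Solve $L_k\psi=f_1+\lambda'$ with the prescribed value of $I_0$. This is possible because $L$ is invertible on $E_0^\perp$. Solve
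\[L_k\omega=f_2+\frac{n-1}N\sum_iu_i^{n-2}\omega_i\,\delta_{y_i},\]
where $\omega_i$ is the regular part at $y_i$, defined as for $u_i$. This is the linearized system of Lemma \ref{lem:sizes}, so $|\omega_i|\lesssim\e$.

\emph{Matching.} Near $y_i$, the function $\omega_i(1-(n-1)N^{-1}u_i^{n-2}\mathsf G)$ is the leading part of the dilation field of $\e u_i\mc K$. The constant $\psi(y_i)$ is a vertical translation. Glue these two Jacobi fields to $\psi\pm\omega$ with the cut-offs used for $S_0$. They do not change $I_i$. By \eqref{eq:xi} and \eqref{eq:pot}, the unmatched remainder has gradient $\lesssim\e+(\e/r_1)^{n-1}$. So the error is again $O(N^{-c})$.

Here $c>0$ does not depend on small $\nu$. Hence $D\mc N(0)$ is onto. It is Fredholm of index zero, so it is invertible, and its inverse has norm $\lesssim1$. The inverse function theorem gives a locally unique solution of $\mc N=0$, of norm $\lesssim\e$. This is $S=S(k,y)$. It is embedded and depends smoothly on $(k,y)$.

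\subsection{Critical points of the reduced area}
Put $\mc E=|S(k,y)|$ and $\lambda=\lambda_k+\lambda'$. Let $r_2=\tau N^{-\nu_0}$ with $\nu_0>0$ small. Move $y_i$ with unit velocity $e$, transporting its frame in parallel. Let $X$ be the resulting velocity of the normal coordinates, multiplied by $\chi(r/r_2)$. It is independent of $t$, and $X=e+O(r^2)$ for $r\le r_2$. The constraint $I_i$ is unchanged when $S$ and $y_i$ move together. Therefore
\begin{equation}\label{eq:env}
\partial_e\mc E=-c_i\cdot\delta I_i(X)=\delta\mc A_\lambda(X).
\end{equation}
The map $e\mapsto\delta I_i(X)$ is invertible, so $\nabla_y\mc E=0$ forces all $c_i=0$. In that case $\partial_k\mc E$ is $\lambda$ paired with the derivative of $I_0$ in $k$, at fixed $S$. Up to $o(1)$, this derivative is $\varphi\mapsto-2\int_{\Sigma_k}\varphi\,\dot v$, where $\dot v$ is the normal velocity of $\Sigma_k$. This pairing is non-degenerate. So at a critical point $\lambda=0$ too, and $S$ is minimal.

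\subsection{Proof of \eqref{eq:R}}
\emph{The gradient.} We compute the last term in \eqref{eq:env}. For $r\le r_2$ the Lie derivative of the metric along $X$ is $O(r+|t|)$. So the region $r\le4C_0\e$ contributes $O(\e^{n+1})$. On each sheet $t=v$, with $p=\nabla v$, the integrand of $\mc A_\lambda$ is
\[1+\mathfrak b(x,v)+\tfrac12|p|^2+O(|v||p|^2+|p|^4),\qquad\mathfrak b=\lambda'v+O(v^2).\]
The term $1$ contributes $O(\e^{n+1})$, by the divergence theorem. The term $\mathfrak b$ contributes $-\int\mathfrak b_v\,X\cdot p+O(\e^{n+1})$, which is $\lesssim\e^nr_2$. The other terms contribute $\lesssim\e^nr_2$ on $\{r\le r_2\}$. Thus
\[\partial_e\mc E=\sum_\pm\int_{r_2\le r\le2r_2}\Big(\frac12|p|^2\operatorname{div}X-\nabla X(p,p)\Big)+\mathrm{err},\qquad|\mathrm{err}|\lesssim\e^n\big(r_2+\e N^{C\nu_0}\big).\]

On this annulus, \eqref{eq:xi} and the bound on $\phi$ give
\[\big|p\mp\e\big(\nabla u^i(y_i)-N^{-1}q_i\nabla\mathsf G\big)\big|\lesssim\e\big(r_2+\e N^{C\nu_0}\big).\]
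So, with the same error, we may replace $p$ by this field and the metric by the Euclidean one. The integral becomes the flux of the stress tensor of a point charge in a constant field. It equals $\e^2N^{-1}q_i\nabla u^i(y_i)\cdot e$ on each sheet. Now $\e^n$ is comparable to $\e^2/N$, and $\e/\tau$ is a negative power of $N$. Comparing with \eqref{eq:dH}, we find, for some $\sigma>0$,
\begin{equation}\label{eq:force}
|\nabla_iR|\le N^{-1-2\sigma}\tau .
\end{equation}

\emph{The value.} The following identities hold up to $O(\e^2N^{-c})$ in total. Outside the balls $B_{r_2}(y_i)$, the excess of $\mc A_\lambda$ over twice the area of the base is
\[\e^2\int(|\nabla u|^2-V_ku^2)=-\e^2\sum_i\int_{\partial B_{r_2}(y_i)}u\,\partial_ru=-\frac{\e^2}N\sum_iq_iu_i .\]
Inside each ball the excess is that of the catenoid over two disks. By the first variation formula for the dilation field, it is $2/n$ times the flux $\e q_i/N$ times the height $\e u_i$. The sum is $-2\e^2\mc H_*$. Since $\mc E=\mc A_\lambda(S)$, we get $|R|\le N^{-2\sigma}$ after decreasing $\sigma$.

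\emph{Higher derivatives.} Parametrize nearby $(k',y')$ by $\mathfrak p=(k'-k,(y_i'-y_i)/\tau)$, with the supremum norm. Pull the problem back by the Fermi coordinates of $\Sigma_{k'}$, and by a diffeomorphism of $\Sigma$ which matches the normal coordinates for $r\le\tau$ and is the identity for $r\ge2\tau$. Each point is affected by at most one $y_i$. On $\{\tau\le r\le2\tau\}$ the coefficients change by $O(|\mathfrak p|)$ at scale $\tau$, and there $|\nabla v|\lesssim\tau w$. Elsewhere the structure \eqref{eq:EL} is preserved, with coefficients smooth in $\mathfrak p$.

So the derivatives of $\mc N$ of each order, including those in $\mathfrak p$, are $\lesssim1$. Differentiating $\mc N=0$ gives the same bound for the solution, and hence for $\mc E$. It also holds for $\mc H_*$, by Lemma \ref{lem:sizes}. Thus $|D^j_{\mathfrak p}R|\lesssim\e^{-2}$ for every $j$.

We may assume that all of the above was proved for a larger $K$ and a larger $\eta$, so that it holds on a ball of fixed radius in $\mathfrak p$. Along segments in that ball use
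\[|F'(0)|\le C_j\|F\|_{C^0}^{1-1/j}\|F\|_{C^j}^{1/j},\]
with $j$ large, for $F=R$ and $F=\nabla_iR$. Together with \eqref{eq:force}, this gives $|D_{\mathfrak p}R|\lesssim N^{-2\sigma}$ and $|D_{\mathfrak p}\nabla_iR|\lesssim N^{-1-2\sigma}\tau$. In particular $\nabla_y^2R$ has norm $\lesssim N^{-1-2\sigma}$ on $\ell^\infty$. Being symmetric, it obeys the same bound on $\ell^2$. As $\tau\le\rho$, this proves \eqref{eq:R}. \qed

\end{document}
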